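\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{mathtools,amssymb,amsthm,bbm,fullpage,enumitem,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbbm 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{One force, one solution for directed polymers in very strong disorder in every dimension}
\author{Claude}
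\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the directed polymer with Gaussian steps in a smooth Gaussian environment on $\Z\times\R^d$, which is equivalent to the viscous Burgers equation with kick forcing. In every dimension and in the whole very strong disorder phase, we show that ratios of partition functions converge almost surely, at a stretched exponential rate. The limit depends on the terminal condition only through its slope. This gives an infinite volume polymer measure and proves, in this setting, the one force--one solution principle conjectured by Bakhtin and Khanin. The proof uses small positive moments of the partition function to force polymers to meet.
\end{abstract}

\maketitle

\section{The directed polymer model}

\subsection{Overview}

A \emph{directed polymer} is a random walk whose law is tilted by a space-time random potential. Its transition probabilities are ratios of partition functions, so an infinitely long polymer can be defined if these ratios converge. In \emph{weak disorder} they do, because the normalized partition function is a martingale with a positive limit. The moment bounds of \cite{J22} and the work that followed have led to a detailed description of that phase.

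\smallskip At low temperature the martingale tends to zero exponentially fast, and it gives no information about ratios. The polymer might then reorganize completely, even near its starting point, each time its length is doubled. Bakhtin and Khanin \cite[Conjecture 1]{BK18} conjectured that this does not happen in any dimension. In the language of the forced Burgers equation, they predict that for each slope there is exactly one stationary solution, and that it is a function of the past of the forcing. This is the \emph{one force--one solution principle}. The known proofs in unbounded space use either weak disorder or the fact that paths in $1+1$ dimensions must cross in order to change places.

\smallskip Theorems~\ref{thm:main} and~\ref{thm:1F1S} below establish the principle for Gaussian kick forcing in the whole \emph{very strong disorder} phase, for every $d$. In particular they apply for $d\geq3$, where two independent random walks eventually stay apart. We also obtain a stretched exponential rate of convergence.

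\subsection{Definition}

Let $d\geq1$ and $\beta>0$. The \emph{environment} $\omega=(\omega_t)_{t\in\Z}$, with law $\P$, consists of independent copies of a centered stationary Gaussian field on $\R^d$. We assume that its covariance function $R$ is smooth, non-negative and supported in $\{|x|\leq r_0\}$, with $R(0)=1$. Let $q$ be the standard Gaussian density on $\R^d$. For integers $s<t$, the \emph{partition function} is
\begin{align*}
Z(s,x;t,y)\coloneqq\int\prod_{s<i\leq t}q(\pi_i-\pi_{i-1})\exp\Big(\beta\sum_{s<i<t}\omega_i(\pi_i)\Big)\,\dd\pi_{s+1}\cdots\dd\pi_{t-1},\qquad\pi_s=x,\ \pi_t=y.
\end{align*}
The normalized integrand defines the \emph{polymer measure} $\mu_{s,x}^{t,y}$, and we write $X$ for the path. The \emph{free energy} is $\varphi\coloneqq\lim_n\frac1n\E[\log Z(0,0;n,0)]\leq\beta^2/2$. The limit exists by \eqref{eq:concat} below. We say that \emph{very strong disorder} holds if
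\begin{align}\label{eq:VSD}\tag{VSD}
\varphi<\beta^2/2.
\end{align}
This is the usual condition that the martingale $e^{-n\beta^2/2}\int Z(0,0;n+1,y)\dd y$ decays exponentially.

For $s<t$ and a function $g$ on $\R^d$, let
\begin{align*}
\cS_{s,t}g(x)\coloneqq\log\int Z(s,x;t,y)e^{\beta\omega_t(y)+g(y)}\dd y.
\end{align*}
Up to reversing time, this is the solution operator of the KPZ equation $\partial_th=\frac12\Delta h+\frac12|\nabla h|^2$ with a kick $\beta\omega_t$ at each integer time. The field $-\nabla h$ solves the kicked Burgers equation. A \emph{global solution} is a sequence $(h_s)_{s\in\Z}$ of continuous functions such that $h_s-\cS_{s,s+1}h_{s+1}$ is constant for each $s$. A function $h$ has \emph{slope} $v\in\R^d$ if $h(x)=v\cdot x+o(|x|)$ as $|x|\to\infty$.

\subsection{Known results}

On a torus, the one force--one solution principle goes back to \cite{S91,EKMS00} and holds in every dimension \cite{GIKP05}. On the line, it was proved by Bakhtin, Cator and Khanin \cite{BCK14} for the inviscid equation, and by Bakhtin and Li \cite{BL19} for the model considered here. The latter is the closest result to ours. It allows more general potentials, but it depends on $d=1$ and gives no rate. See also \cite{Li26} for continuous time and \cite{JR20} for planar lattice polymers.

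\smallskip For $d\geq3$ and small $\beta$, attracting global solutions were constructed in \cite{K97}; see also \cite{HKN26}. For the lattice model, the infinite volume polymer measure exists throughout weak disorder \cite{CY06}, where a local limit theorem is now also available \cite{JL26}. Junk and Lacoin \cite{JL24,JL25} showed that on the lattice every $\beta$ belongs either to weak or to very strong disorder.

\smallskip Outside weak disorder and for $d\geq2$, stationary solutions and Gibbs measures have been obtained as weak limits \cite{D20,GJR}. This yields neither uniqueness nor convergence in a fixed environment. For first passage percolation, coalescence in general dimension is studied in \cite{A20} under unproved hypotheses on the fluctuations.

\subsection{One force, one solution in very strong disorder}

Our main result is the following.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:VSD}. There exists $\gamma>0$ with the following property. For every $v\in\R^d$ there is a continuous random function $B_v$, determined by $(\omega_t)_{t\geq1}$, and for every $r>0$ there is a random $N_0$ with $\P(N_0>N)\leq C(r)N^{-\gamma}$, such that the following hold.
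\begin{enumerate}[leftmargin=.8cm,label=(\roman*)]
\item Whenever $N'\geq N\geq N_0$ and $|y/N'-v|\leq N^{-1/8}$,
\begin{align*}
\sup_{|x|\leq r}\Big|\log\frac{Z(0,x;N',y)}{Z(0,0;N',y)}-B_v(x)\Big|\leq e^{-N^\gamma}.
\end{align*}
\item Almost surely, for all $x$, the measure $\mu_{0,x}^{N,y}$ converges as $N\to\infty$ and $y/N\to v$, in total variation on every finite time interval, to the law $\mu_x^v$ of a Markov chain. For $|x|\leq r$ and $N\geq N_0$,
\begin{align*}
\big\|\mu^v_x(X_N\in\cdot)-\mu^v_0(X_N\in\cdot)\big\|_{\mathrm{TV}}\leq e^{-N^\gamma}.
\end{align*}
\end{enumerate}
\end{theorem}

Let $B_{v,s}$ denote the function $B_v$ evaluated in the environment $(\omega_{s+t})_{t\in\Z}$.

\begin{theorem}\label{thm:1F1S}
Assume \eqref{eq:VSD} and let $v\in\R^d$.
\begin{enumerate}[leftmargin=.8cm,label=(\roman*)]
\item Almost surely, $(B_{v,s})_{s\in\Z}$ is a global solution and each $B_{v,s}$ has slope $v$.
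\item Almost surely, for all sequences of continuous functions $g_N$ with $\sup_y\frac{|g_N(y)-v\cdot y|}{N+|y|}\to0$, we have
\begin{align*}
\cS_{0,N}g_N-\cS_{0,N}g_N(0)\longrightarrow B_v\qquad\text{locally uniformly.}
\end{align*}
For $g_N(y)=v\cdot y$, the error on any compact set is eventually at most $2e^{-N^\gamma}$.
\item Let $(h_s)$ be a random global solution of slope $v$ such that the law of $h_s-h_s(0)$ does not depend on $s$. Then $h_s-h_s(0)=B_{v,s}$ almost surely. Moreover, the law of $B_v$ is the only invariant distribution on continuous functions of slope $v$ modulo constants.
\end{enumerate}
\end{theorem}

Both theorems are proved in Section~\ref{sec:proofs}, using an estimate on the fluctuations that we state in Section~\ref{sec:scale}.

\begin{remark}
\begin{enumerate}[leftmargin=.8cm,label=(\roman*)]
\item Condition \eqref{eq:VSD} holds exactly on a half-line $\beta>\bar\beta_c$, with $\bar\beta_c<\infty$. Indeed, $\varphi-\beta^2/2$ is continuous, and non-increasing by Kahane's inequality. Splitting space into unit cubes and using $(\sum_ia_i)^p\leq\sum_ia_i^p$ with $p=1/\beta$ gives $\varphi\leq\beta\log(C\beta^{d/2})$ for $\beta\geq1$, with $C$ independent of $\beta$. Our results apply arbitrarily close to $\bar\beta_c$.
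\item Any positive viscosity can be reduced to our normalization by rescaling space and $\beta$.
\item The exceptional null set depends on $v$. We make no claim about all slopes simultaneously.
\end{enumerate}
\end{remark}

\subsection{Extensions and further research}

The conjecture in \cite{BK18} is broader than what we prove. It also covers general convex Hamiltonians, non-Gaussian forcing and the inviscid limit. Our argument uses that both the steps and the environment are Gaussian, so it does not apply to the lattice model. We also do not prove the analogue of \cite{JL24}, which would say that weak disorder holds whenever \eqref{eq:VSD} fails.

\section{Small moments and the scale of the fluctuations}\label{sec:scale}

From now on we assume \eqref{eq:VSD}. Constants $c,C>0$ depend only on $d$, $\beta$ and $R$, unless stated otherwise.

\subsection{Background}

We center the logarithm of the partition function by setting
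\begin{align*}
T(s,x;t,y)\coloneqq\log Z(s,x;t,y)-(t-s)\varphi,\qquad F(s,x;t,y)\coloneqq T(s,x;t,y)+\frac{|y-x|^2}{2(t-s)},
\end{align*}
and we write $F_n\coloneqq F(0,0;n,0)$. Translating each $\omega_t$ by its own vector preserves $\P$. Hence the field $(x,y)\mapsto F(s,x;t,y)$ is stationary in $x$ and $y$ separately, and its law depends only on $t-s$. This \emph{shear invariance} is also the basis of \cite{BL19,BD23}.

Let $V_t(x)\coloneqq d+\beta\sup_{|y-x|_\infty\leq1}|\omega_t(y)|$, which has Gaussian tails. For $s<t<u$ and all $x,y,z$,
\begin{align}\label{eq:concat}
T(s,x;u,z)\geq T(s,x;t,y)+T(t,y;u,z)-V_t(y).
\end{align}
Indeed, $y'\mapsto T(s,x;t,y')+\frac12|y'-y|^2$ is convex, and so is $y'\mapsto T(t,y';u,z)+\frac12|y'-y|^2$. We restrict $X_t$ to the unit cube centered at $y$ and apply Jensen's inequality.

By \eqref{eq:concat} and superadditivity, $\E[F_n]\leq C$, and for $p>0$ the limit $\Lambda(p)\coloneqq\lim_n\frac1n\log\E[e^{pF_n}]$ exists and satisfies
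\begin{align}\label{eq:super}
\E[e^{pF_n}]\leq e^{n\Lambda(p)+Cp}.
\end{align}
Gaussian concentration gives $0\leq\Lambda(p)\leq\beta^2p^2/2$, and \eqref{eq:VSD} says that $\Lambda(1)>0$.

\smallskip We use three known inequalities.
\begin{enumerate}[leftmargin=.8cm,label=(\Alph*)]
\item \emph{Gaussian convexity} \cite[Theorem 1]{C23}. If $f$ is a convex function of a Gaussian vector and has all exponential moments, then $p\mapsto p^{-1}\log\E[e^{pf}]$, defined as $\E[f]$ at $p=0$, is convex on $\R$. By conditioning on finitely many Gaussian coordinates and passing to the limit, this applies to $\psi_n(p)\coloneqq p^{-1}\log\E[e^{pF_n}]$.
\item \emph{The Pr\'ekopa--Leindler inequality} (see \cite{B74} for infinite dimension). Let $\mathfrak m$ be a product of a Lebesgue measure and a Gaussian measure, and let $\theta\in(0,1)$. If $f,f_0,f_1\geq0$ are measurable and $f((1-\theta)z+\theta z')\geq f_0(z)^{1-\theta}f_1(z')^\theta$ for all $z,z'$, then $\int f\dd\mathfrak m\geq(\int f_0\dd\mathfrak m)^{1-\theta}(\int f_1\dd\mathfrak m)^\theta$.
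\item \emph{Kahane's inequality} \cite{K85}. Let $\Phi$ be a continuous centered Gaussian field, $\nu$ a finite measure and $p\in(0,1)$. Then $\E[(\int e^{\Phi-\operatorname{Var}(\Phi)/2}\dd\nu)^p]$ does not increase when the covariance of $\Phi$ is increased pointwise.
\end{enumerate}
By (A), $\Lambda(p)/p$ is convex and vanishes at $0$. Therefore $\Lambda(p)/p^2$ is non-decreasing.

\subsection{Comparison of two scales}

Fix an integer $n_*>1/\Lambda(1)$. For real $n\geq n_*$, define $p_n\in(0,1)$ by $n\Lambda(p_n)=1$, and let $p_n\coloneqq p_{n_*}$ for $n<n_*$. Set
\begin{align*}
\sigma_n\coloneqq1/p_n,\qquad w_n\coloneqq\sqrt{n\sigma_n},\qquad G_n\coloneqq1+\log n+\max_{k\leq n}|\E[F_k]|.
\end{align*}
The monotonicity of $\Lambda(p)/p^2$ gives
\begin{align}\label{eq:upper_reg}
1\leq\sigma_n\leq\sigma_{Ln}\leq\sqrt L\,\sigma_n\qquad\text{for all }n,L\geq1.
\end{align}
We think of $\sigma_n$ as the energy that can be gained in time $n$ with a probability of order one. The quantity $G_n$ is the energy lost by pinning the ends of the polymer. The next result is our main tool.

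\begin{theorem}\label{thm:scale}
There exists $\chi\in(0,1/2]$ such that $G_n\leq C\sigma_n$ and $\sigma_{Ln}\geq cL^\chi\sigma_n$ for all $n,L\geq1$.
\end{theorem}

As in \cite{JL24}, the proof exploits rare favorable stretches of the environment. Each stretch loses an energy $G_n$ when it is attached to the rest of the path, and this loss might exceed the entropy gained from choosing where to put it. We therefore interpolate linearly between a typical configuration and one with favorable stretches. This reduces the loss, while the stretches can still be located from the energy collected along the path.

\smallskip Theorem~\ref{thm:scale} is used as follows. Two polymers that avoid each other collect almost independent energies, so their joint weight has a $p$-th moment growing at rate at most $2\Lambda(p)$. Two polymers that follow the same route achieve the rate $\Lambda(2p)\geq4\Lambda(p)$. Since $G_n\leq C\sigma_n$, this difference dominates the boundary effects after a bounded multiple of the time $1/\Lambda(p)$. Each dyadic time interval thus has a fixed chance of forcing the polymers together. This takes the place of planarity.

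\section{Proofs}\label{sec:proofs}

\subsection{Moment estimates}

The first lemma combines the fractional moment method of \cite{CV06} with \eqref{eq:concat}. Its use in Lemma~\ref{lem:G} is in the spirit of \cite{A97}. For a tiling of $\R^d$ by cubes of side $w$, we often use that
\begin{align}\label{eq:cubesum}
\textstyle\sum_{Q'}e^{-a\dist(Q,Q')^2/w^2}\leq C(1+1/a)^{d/2}\qquad\text{for }a>0.
\end{align}

\begin{lemma}\label{lem:box}
Let $p\in(0,1]$, $1\leq k\leq n$ and $G\geq\max(G_k,1/p)$. For all cubes $Q,Q'$ of side $w=\sqrt{kG}$,
\begin{align}\label{eq:box}
\E\Big[\sup_{x\in Q,y\in Q'}e^{pF(0,x;n,y)}\Big]\leq e^{CpG}\,\E[e^{pF_{n+2k}}]\leq e^{(n+2k)\Lambda(p)+CpG}.
\end{align}
If $n\geq3k$, then
\begin{align}\label{eq:lower_mom}
\log\E[e^{pF_n}]\geq(n-2k)\Lambda(p)-CpG-C\log(n/k).
\end{align}
\end{lemma}

\begin{proof}
By shear invariance we may take $Q=Q'=[0,w]^d$. Let $(x^*,y^*)$ be a measurable maximizer in \eqref{eq:box}. By \eqref{eq:concat},
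\begin{align*}
T(-k,0;n+k,0)\geq T(0,x^*;n,y^*)+\big[T(-k,0;0,x^*)-V_0(x^*)-V_n(y^*)+T(n,y^*;n+k,0)\big].
\end{align*}
The first term is at least $F(0,x^*;n,y^*)-CG$. Given $(\omega_t)_{0<t<n}$, the bracket has mean at least $-CG$. Jensen's inequality and \eqref{eq:super} give \eqref{eq:box}.

Let $n'=n-2k$. Decompose $Z(0,0;jn',0)$ according to the cubes visited at the multiples of $n'$, and use $(\sum a_i)^p\leq\sum a_i^p$. Since $\E[(\int_Qe^{\beta\omega_0})^p]\leq(Cw^d)^p\leq e^{CpG}$, letting $j\to\infty$ yields
\begin{align*}
e^{n'\Lambda(p)}\leq e^{CpG}\sum_{Q'}\E\Big[\sup_{x\in Q,y\in Q'}e^{pT(0,x;n',y)}\Big]\leq e^{CpG}(n/k)^{d/2}\,\E[e^{pF_n}].
\end{align*}
The last inequality is \eqref{eq:cubesum} together with the first inequality in \eqref{eq:box}.
\end{proof}

\begin{lemma}\label{lem:G}
For $k\leq N$,
\begin{align}\label{eq:G}
G_N\leq CG_k+C\big(1+\log(N/k)\big)\sigma_N.
\end{align}
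If $n\leq N$ and $G\geq\max(G_N,\sigma_N)$, then $Y=|F_n|$ and $Y=\sup_yT(0,0;n,y)^+$ both satisfy $\E[e^{p_NY}]\leq e^{Cp_NG}$. In particular, $\|Y\|_2\leq CG$.
\end{lemma}

\begin{proof}
Let $p=p_N$, so that $\psi_n(p)\leq C\sigma_N$ for $n\leq N$. For $3k\leq n\leq N$, (A) gives $\E[F_n]\geq2\psi_n(p/2)-\psi_n(p)$, and we bound $\psi_n(p/2)$ from below by \eqref{eq:lower_mom}. For $n<3k$ we use \eqref{eq:concat}. This proves \eqref{eq:G}. The claim for $|F_n|$ follows from $\psi_n(-p)\geq2\E[F_n]-\psi_n(p)$. The claim for the supremum follows from \eqref{eq:box} with $k=n$ and \eqref{eq:cubesum}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:scale}}

Fix a large $N=5^\tau$ and a number $G\geq\max(G_N,\sigma_N)$. Write $\langle\cdot\rangle$ for expectation under $\mu_{0,0}^{N,0}$ and $\Q$ for the joint law of $(\omega,X)$. For $I=[s,t]$, let $\xi_I\coloneqq T(s,X_s;t,X_t)$. A set $\cT\subset(0,N)$ of times cuts $[0,N]$ into intervals $I$. The density of $(X_t)_{t\in\cT}$ under $\mu_{0,0}^{N,0}$, evaluated at $X$, is denoted by $\rho_\cT$ and satisfies
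\begin{align}\label{eq:rho}
\log\rho_\cT=\sum_I\xi_I+\beta\sum_{t\in\cT}\omega_t(X_t)-F_N.
\end{align}
Let $\mathfrak B\coloneqq\{\max_t|X_t|_\infty\leq N^2\}$. By \eqref{eq:concat} and by computing a volume,
\begin{align}\label{eq:rho_bounds}
\log\rho_\cT\leq2\sum_{t\in\cT}V_t(X_t),\qquad\langle\ind_{\mathfrak B}/\rho_\cT\rangle\leq(2N^2)^{d|\cT|}.
\end{align}
If we bound the partition function from below by Jensen's inequality, we see that the $\Q$-law of $X$ has density at most $e^{CN}$ with respect to the Gaussian bridge. Hence $\Q(\mathfrak B^c)\leq e^{-cN^3}$. Let $\mathfrak G$ be the event that $\mathfrak B$ occurs and that $V_t(x)\leq\log N$ for all $0<t<N$ and $|x|_\infty\leq N^2$. Then $\Q(\mathfrak G)\to1$ as $N\to\infty$.

Set $U(t)\coloneqq\xi_{[0,t]}$ for $1\leq t\leq N$. We claim that $\Q[\ind_{\mathfrak G}U(t)^2]\leq CG^2$. Lemma~\ref{lem:G} controls $U(t)^+$, $\xi_{[t,N]}^+$ and $|F_N|$. The negative part of $U(t)$ is then controlled by \eqref{eq:rho} and \eqref{eq:rho_bounds} with $\cT=\{t\}$.

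Let $U_j(t)$ be the average of $U$ over the block $(a5^j,(a+1)5^j]$, $a\in\Z$, that contains $t$. By orthogonality,
\begin{align}\label{eq:bessel}
\sum_{j<\tau}\alpha_j^2\leq CG^2,\qquad\text{where }\alpha_j^2\coloneqq\Q\Big[\ind_{\mathfrak G}\frac1N\sum_{t=1}^N\big(U_j(t)-U_{j+1}(t)\big)^2\Big].
\end{align}

\begin{proposition}\label{prop:step}
There exists $b_0$ such that the following holds for large $N$. Let $b\geq b_0$ and $m=5^j$ satisfy $n_*b^2\leq m\leq N/b^2$ and $p_{m/b^2}G\leq b$. Then
\begin{align*}
p_{m/b^2}-p_{50m}\geq\frac c{\alpha_j+\sigma_N+\log N}.
\end{align*}
\end{proposition}

\begin{proof}
We choose first a large $C_1$, then a small $\eps$, and then a large $b_0\geq C_1$. The constants $C$ do not depend on $\eps$ or $b_0$, and in Step 1 they do not depend on $C_1$. Put
\begin{align*}
p\coloneqq p_{m/(C_1b)},\qquad\eta\coloneqq\frac\eps{\alpha_j+\sigma_N+\log N},\qquad\kappa\coloneqq\eps\eta,\qquad p'\coloneqq p-\kappa.
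\end{align*}
Then $p_N\leq p\leq p_{m/b^2}$, $m\Lambda(p)=C_1b$ and $pG\leq b$. Since $\eta\leq\eps p$ and $p\leq p_{n_*}<1$, we have $\eta\leq\min(p',1-p')$ for small $\eps$. It suffices to prove $p'>p_{50m}$, so we assume for contradiction that
\begin{align}\label{eq:contra}
m\Lambda(p')\leq1/50.
\end{align}

\smallskip\textbf{Step 1: a favorable stretch.} We claim that there is a number $A$ with
\begin{align}\label{eq:spike}
A\geq b/\kappa\qquad\text{and}\qquad\P(F_m\geq A)\geq e^{-(p+\kappa)A}.
\end{align}
Otherwise, splitting the expectation at $b/\kappa$ and using $p/\kappa\leq Cb/\eps^2$, we get for large $b_0$
\begin{align*}
\E[e^{pF_m}]\leq e^b\,\E[e^{p'F_m}]+(1+p/\kappa)e^{-b}\leq Ce^b.
\end{align*}
However, \eqref{eq:lower_mom} with $k=\lfloor m/3\rfloor$ and with $b/p$ in place of $G$ gives $\log\E[e^{pF_m}]\geq C_1b/3-Cb$. For large $C_1$ this is a contradiction. Note that \eqref{eq:spike} and $\E[e^{3F_m}]\leq e^{Cm}$ imply $A\leq Cm$.

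\smallskip\textbf{Step 2: typical configurations.} Let $k\coloneqq N/(5m)$. For $0\leq i<k$ and $1\leq u\leq m$, let
\begin{align*}
I_{i,u}\coloneqq[(5i+1)m+u,\,(5i+3)m+u].
\end{align*}
For fixed $u$, the set $\cT_u$ of endpoints of these intervals cuts $[0,N]$ into $2k+1$ intervals, with lengths in $[m,3m]$. Define
\begin{align*}
\Xi_i\coloneqq\frac1m\sum_{u=1}^m\xi_{I_{i,u}},\qquad D\coloneqq-\frac1m\sum_{u=1}^m\log\rho_{\cT_u}.
\end{align*}
By \eqref{eq:rho}, for $s<t<N$ we have $U(t)-U(s)-\xi_{[s,t]}=\beta\omega_s(X_s)+\log\rho_{\{t\}}-\log\rho_{\{s,t\}}$. By \eqref{eq:rho_bounds}, on $\mathfrak G$ this has $L^1(\Q)$-norm at most $C\log N$. Up to such an error, $\Xi_i$ equals $U_j((5i+4)m)-U_j((5i+2)m)$, and $U_{j+1}$ takes the same value at these two times. By Markov's inequality, there is thus an event $\mathcal K\subset\mathfrak B$ with $\Q(\mathcal K)\geq1/2$ on which
\begin{align}\label{eq:K0}
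\sum_i|\Xi_i|\leq Ck(\alpha_j+\log N),\qquad F_N\geq-CG,\qquad D\geq-Ck\log N.
\end{align}

\smallskip\textbf{Step 3: configurations with favorable stretches.} For $S\subset\{0,\dots,k-1\}$, let $\P_S$ be $\P$ conditioned on
\begin{align*}
T\big((5i+2)m,0;(5i+3)m,0\big)\geq A\qquad\text{for all }i\in S,
\end{align*}
and let $\Q_S$ be the corresponding law of $(\omega,X)$. We construct an event $\mathcal K_S\subset\mathfrak B$ with $\Q_S(\mathcal K_S)\geq1/2$ on which these conditions hold and
\begin{align}\label{eq:KS}
\sum_i|\Xi_i-A\ind_S(i)|\leq Ck\,\frac{b+\kappa A}p,\qquad F_N\geq A|S|-CkG,\qquad D\geq-Ck\log N.
\end{align}
Define $\mathfrak G'$ like $\mathfrak G$, but using only the times in $\bigcup_u\cT_u$. The conditioning does not affect the environment at these times, and $\dd\P_S/\dd\P\leq e^{CN}$. Hence $\Q_S(\mathfrak G')\to1$ uniformly in $S$. On $\mathfrak G'$, the bound on $D$ follows from \eqref{eq:rho_bounds}. Applying \eqref{eq:concat} at the ends of the stretches, and Lemma~\ref{lem:G} between them, gives
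\begin{align}\label{eq:FS}
\E_S\big[(F_N-A|S|)^-\big]\leq CkG.
\end{align}

Fix $u$. For an interval $I$ cut out by $\cT_u$, let $A_I\coloneqq A$ if $I=I_{i,u}$ for some $i\in S$, and $A_I\coloneqq0$ otherwise. Write $\tilde\xi_I\coloneqq\xi_I-A_I$. By \eqref{eq:rho}, \eqref{eq:rho_bounds} and \eqref{eq:FS},
\begin{align}\label{eq:sum_lower}
\Q_S\Big[\ind_{\mathfrak G'}\Big(\sum_I\tilde\xi_I\Big)^-\Big]\leq CkG.
\end{align}
Tile space by cubes of side $\sqrt{mb/p}$. For $I=[s,t]$, \eqref{eq:box} and \eqref{eq:spike} give
\begin{align*}
\E_S\Big[\sup_{x\in Q,y\in Q'}e^{p(T(s,x;t,y)-A_I)}\Big]\leq\exp\Big(Cb+\kappa A-\frac{p\dist(Q,Q')^2}{6m}\Big).
\end{align*}
By Jensen's inequality, the square root of the right-hand side bounds the same expectation with $p/2$ in place of $p$. Different intervals are independent under $\P_S$, and $e^{p(x^++x)/2}\leq e^{px}+e^{px/2}$. Summing over the cubes visited at the times in $\cT_u$, we obtain
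\begin{align}\label{eq:sum_upper}
\E_S\Big[\sup_X\exp\Big(\frac p2\sum_I(\tilde\xi_I^++\tilde\xi_I)\Big)\Big]\leq e^{Ck(b+\kappa A)}.
\end{align}
Since $|x|=2(x^++x)-3x$ and $G\leq b/p$, \eqref{eq:sum_lower} and \eqref{eq:sum_upper} imply $\Q_S[\ind_{\mathfrak G'}\sum_I|\tilde\xi_I|]\leq Ck(b+\kappa A)/p$. We average over $u$ and apply Markov's inequality, here and in \eqref{eq:FS}, to obtain $\mathcal K_S$.

\smallskip\textbf{Step 4: interpolation.} We use the coordinates $z=(X,\zeta)$, where $\zeta_t\coloneqq\omega_t(X_t+\cdot)$ is the environment seen from the path. The $\zeta_t$ range over the linear space of continuous functions of at most linear growth, which has full measure. For $I=[s,t]$, write $\nabla X_i=X_i-X_{i-1}$ and substitute $\pi=X+y$ in the partition function. This gives $\xi_I=\cH_I+\cL_I$, where
\begin{align*}
\cH_I(z)&\coloneqq\sum_{s<i\leq t}\big(\log q(\nabla X_i)-\varphi\big)+\beta\sum_{s<i<t}\zeta_i(0),\\
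\cL_I(z)&\coloneqq\log\int\exp\Big(\beta\sum_{s<i<t}\big(\zeta_i(y_i)-\zeta_i(0)\big)-\sum_{s<i\leq t}\big(\nabla X_i\cdot\nabla y_i+\tfrac12|\nabla y_i|^2\big)\Big)\dd y
\end{align*}
and $y_s=y_t=0$. The function $\cH_I$ is concave. By H\"older's inequality, $\cL_I$ is convex. We omit the index if $I=[0,N]$. For fixed $X$ the map $\omega\mapsto\zeta$ preserves $\P$, so with $\mathfrak m\coloneqq\mathrm{Leb}\otimes\P$ we have
\begin{align*}
\dd\Q=e^{-\cL}\dd\mathfrak m,\qquad F_N=\cH+\cL,\qquad-\log\rho_{\cT_u}=\cL-\textstyle\sum_I\cL_I.
\end{align*}

Let $\theta\coloneqq1/(\eta A)$, so that $\theta\leq\eps/b$. For $z\in\mathcal K$ and $z'\in\mathcal K_S$, put $z_\theta\coloneqq(1-\theta)z+\theta z'$, which lies in $\mathfrak B$. For a function $f$, write $\delta f\coloneqq(1-\theta)f(z)+\theta f(z')-f(z_\theta)$. Then $\delta\cL_I\geq0\geq\delta\cH_I$, and $\cH-\sum_I\cH_I$ is linear. Therefore
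\begin{align}\label{eq:gap}
\sum_i|\delta\Xi_i|\leq\frac1m\sum_u\sum_I(\delta\cL_I-\delta\cH_I)=\delta\cL-\delta D-\delta\cH.
\end{align}
Define
\begin{align*}
\Psi\coloneqq p'\cH-(1-p')\cL+\eta D,\qquad\Psi_S\coloneqq\Psi-\eta\sum_i|\Xi_i-\theta A\ind_S(i)|.
\end{align*}
Since $\eta\leq\min(p',1-p')$, \eqref{eq:gap} shows that $-\delta\Psi\geq\eta\sum_i|\delta\Xi_i|$. By the triangle inequality,
\begin{align*}
\Psi_S(z_\theta)&\geq(1-\theta)\Psi(z)+\theta\Psi(z')-\eta\sum_i|\Xi_i(z)|-\eta\theta\sum_i|\Xi_i(z')-A\ind_S(i)|\\
&\geq(1-\theta)\Psi(z)+\theta\Psi(z')-C\eps k.
\end{align*}
In the last line we used \eqref{eq:K0}, \eqref{eq:KS} and $\eta\theta(b+\kappa A)/p\leq2\kappa/p\leq\eps$. Now $e^\Psi\dd\mathfrak m=e^{p'F_N+\eta D}\dd\Q$, so \eqref{eq:spike}, \eqref{eq:K0} and \eqref{eq:KS} give
\begin{align*}
\int_{\mathcal K}e^\Psi\dd\mathfrak m\geq\tfrac12e^{-Cb-C\eps k},\qquad\int_{\mathcal K_S}e^\Psi\dd\mathfrak m\geq\tfrac12e^{-k(2\kappa A+Cb)-C\eps k}.
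\end{align*}
As $\theta\kappa A=\eps$ and $\theta b\leq\eps$, inequality (B) yields
\begin{align}\label{eq:PL}
\int_{\mathfrak B}e^{\Psi_S}\dd\mathfrak m\geq e^{-Cb-C\eps k}\qquad\text{for every }S.
\end{align}

\smallskip\textbf{Step 5: summing over $S$.} We have $\eta\theta A=1$, and $e^{-|x|}+e^{-|x-1|}\leq1+e^{-1}$ for all $x$. Hence $\sum_Se^{\Psi_S}\leq(1+e^{-1})^ke^\Psi$. By \eqref{eq:rho_bounds} and Jensen's inequality, $\langle\ind_{\mathfrak B}e^{\eta D}\rangle\leq e^{C\eps k}$. By \eqref{eq:super} and \eqref{eq:contra}, $\E[e^{p'F_N}]\leq Ce^{k/10}$. Summing \eqref{eq:PL} over the $2^k$ sets $S$, we conclude that
\begin{align*}
k\Big(\log\frac2{1+e^{-1}}-\frac1{10}-C\eps\Big)\leq Cb.
\end{align*}
The logarithm exceeds $1/3$, and $k\geq b^2/5$. This is a contradiction for small $\eps$ and large $b_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scale}]
Write $s(\tau)\coloneqq\sigma_{5^\tau}$ and $g(\tau)\coloneqq G_{5^\tau}$. Let $\tau$ be large, and suppose that
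\begin{align*}
G\geq\max\big(g(\tau+h),s(\tau+h)\big),\qquad b\geq\max\big(b_0,G/s(\tau)\big),\qquad h\geq C\log b.
\end{align*}
We apply Proposition~\ref{prop:step} with $N=5^{\tau+h}$ to all $j$ with $5^\tau b^2\leq5^j\leq N/b^2$. By \eqref{eq:bessel}, at least $h/4$ of these satisfy $\alpha_j\leq CG/\sqrt h$. The corresponding intervals $[5^j/b^2,50\cdot5^j]$ lie in $[5^\tau,N]$, and no point belongs to more than $C\log b$ of them. Summing gives
\begin{align}\label{eq:window}
\frac1{s(\tau)}-\frac1{s(\tau+h)}\geq\frac{ch}{(\log b)\big(G/\sqrt h+s(\tau+h)+\tau+h\big)}.
\end{align}

We first show that $s(\tau)\geq\tau^{1/4}$ for infinitely many $\tau$. By \eqref{eq:G} with $k=1$, we have $g(\tau)\leq C\tau s(\tau)$. If the claim failed, we could use \eqref{eq:window} with $h=\tau$ and $G=b=C\tau^{5/4}$. This would give $1/s(\tau)-1/s(2\tau)\geq c/\log\tau$ for all large $\tau$, which is impossible because the sum over $\tau=2^i$ diverges.

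Fix a large constant $L$, and then a constant $b_1\geq L^{10}$ that is large depending on $L$. Call a pair $(\tau,b)$ \emph{admissible} if
\begin{align*}
b\geq b_1,\qquad g(\tau)\leq b\,s(\tau),\qquad\tau+b\leq b^{4/5}s(\tau).
\end{align*}
By the previous paragraph, $(\tau,C\tau)$ is admissible for some arbitrarily large $\tau$.

Let $(\tau,b)$ be admissible and put $h\coloneqq\lceil b^{9/10}\rceil$. If $\tau\leq\tau'\leq\tau+h$ and $s(\tau')\leq3Ls(\tau)$, then \eqref{eq:G} gives
\begin{align}\label{eq:g_stable}
g(\tau')\leq Cb\,s(\tau),
\end{align}
with $C$ independent of $L$. Suppose that $s(\tau+h)<Ls(\tau)$. Then \eqref{eq:window}, with $G=Cb\,s(\tau)$ and with $Cb$ in place of $b$, implies
\begin{align*}
1\geq\frac{cb^{9/10}}{(\log b)(b^{11/20}+L+b^{4/5})},
\end{align*}
which is false for large $b_1$. So there is a first $\tau'\leq\tau+h$ with $s(\tau')\geq Ls(\tau)$, and $s(\tau')\leq3Ls(\tau)$ by \eqref{eq:upper_reg}. If $L$ is large enough, then \eqref{eq:g_stable} and $\tau'+b\leq2(\tau+b)$ show that $(\tau',\max(b/2,b_1))$ is admissible.

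After finitely many iterations we have $b=b_1$. From then on, each iteration increases $\tau$ by at most $b_1$, multiplies $s$ by at least $L$, and preserves $g\leq b_1s$. Together with monotonicity and \eqref{eq:upper_reg}, this proves the theorem.
\end{proof}

\subsection{Uniform estimates}

Theorem~\ref{thm:scale} implies $\log w_n\leq C\sigma_n$ and $\sum_{i\leq j}(1+j-i)\sigma_{2^i}\leq C\sigma_{2^j}$. By \eqref{eq:upper_reg}, the velocity scale $\upsilon_n\coloneqq w_n/n=\sigma_n/w_n$ satisfies $\upsilon_{Ln}\leq L^{-1/4}\upsilon_n$. For a constant $C_2$ and $n=t-s$, let $M(s,t)$ be the least $M\geq0$ such that, for all $x,y\in\R^d$,
\begin{align*}
|F(s,x;t,y)|+V_s(x)+V_t(y)\leq\sigma_n\Big(M+C_2\log\Big(1+\frac{|x|+|y|}{w_n}\Big)\Big).
\end{align*}
This variable depends only on $\omega_s,\dots,\omega_t$.

\begin{lemma}\label{lem:M}
If $C_2$ is large enough, then $\P(M(s,t)>K)\leq Ce^{-cK}$ for all $s<t$ and $K\geq1$.
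\end{lemma}

\begin{proof}
By shear invariance and a union bound over pairs of cubes of side $w_n$, it suffices to show that the supremum of the left-hand side over $x,y\in[0,w_n]^d$, divided by $\sigma_n$, has uniformly exponential tails. This is clear for $V$, and for $\sup F$ it follows from \eqref{eq:box}. It remains to bound $\inf F$. For $n\leq3$ we apply \eqref{eq:concat} directly.

Otherwise, let $2^{j+2}\leq n<2^{j+3}$, and let $x_i,y_i$ be the points of $w_{2^i}\Z^d$ closest to $x,y$. We apply \eqref{eq:concat} along
\begin{align*}
(0,x),\ (1,x_0),\ (2,x_1),\ \dots,\ (2^j,x_j),\ (n-2^j,y_j),\ \dots,\ (n-1,y_0),\ (n,y).
\end{align*}
The first and last steps cost at most $C$. As $x$ and $y$ vary, there are at most $C2^{d(j-i)}$ possible steps at level $i$. By Lemma~\ref{lem:G} and Theorem~\ref{thm:scale}, the cost $-T+V$ of each has an exponential tail on the scale $\sigma_{2^i}$. With probability at least $1-Ce^{-cK}$, for every $i$, all steps at level $i$ therefore cost at most $\sigma_{2^i}(K+C(1+j-i))$. The total is at most $CK\sigma_n$.
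\end{proof}

The next two lemmas are deterministic. They are a form of Newman's straightness estimate \cite{N95}; see also \cite{BL19}.

\begin{lemma}\label{lem:mid}
Let $s<t<u$ with $t-s,\,u-t\in[k/2,8k]$, and assume that $M(s,t)$, $M(t,u)$ and $M(s,u)$ are at most $K$, where $K\geq1$. Let $\bar y$ be the value at time $t$ of the linear interpolation between $(s,x)$ and $(u,z)$. If $\lambda^2\geq C(K+\log(1+(|x|+|z|)/w_k))$, then
\begin{align*}
\mu_{s,x}^{u,z}\big(|X_t-\bar y|>\lambda w_k\big)\leq e^{-c\sigma_k\lambda^2}.
\end{align*}
\end{lemma}

\begin{proof}
The logarithm of the density of $X_t$ at $y=\bar y+w_ka$ is at most
\begin{align*}
F(s,x;t,y)+F(t,y;u,z)+\beta\omega_t(y)-F(s,x;u,z)-c\sigma_k|a|^2.
\end{align*}
For $|a|\geq\lambda$, the first four terms add up to at most $\frac c2\sigma_k|a|^2$. We integrate and use $\log w_k\leq C\sigma_k$.
\end{proof}

\begin{lemma}\label{lem:outer}
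Let $K\geq1$, $J\geq2$, $t_0\in\{0,2n\}$, $t_j=2^{j+6}n$ for $1\leq j<J$, and $t_J=N\in[2^{J+6}n,2^{J+7}n)$. Assume that $M(t_i,t_j)\leq K2^{j/4}$ whenever $0<j-i\leq2$. Then, for $|y|\leq\upsilon_nN$ and all $z,z'\in\R^d$,
\begin{align*}
T(t_0,z;N,y)-T(t_0,z';N,y)\leq CK\sigma_n+\frac{|z|^2+|z'|^2}{8n}.
\end{align*}
\end{lemma}

\begin{proof}
Consider $X$ under $\mu_{t_0,z}^{N,y}$, and let $v_j$ be its average velocity on $[t_{j-1},t_j]$. We apply Lemma~\ref{lem:mid} conditionally on $X_{t_{j-1}}$ and $X_{t_{j+1}}$, and take a union bound over $j$. With probability at least $1/2$, for all $1\leq j<J$,
\begin{align*}
|v_{j+1}-v_j|\leq C\upsilon_n2^{-j/4}\Big(K2^{j/4}+\log\Big(1+\frac{|X_{t_{j-1}}|+|X_{t_{j+1}}|}{w_n}\Big)\Big)^{1/2}.
\end{align*}
The velocity $\bar v=(y-z)/(N-t_0)$ is a weighted average of the $v_j$. Put $D\coloneqq\max_j|v_j-\bar v|/\upsilon_n$, so that $|X_{t_j}|\leq|z|+C2^j(1+D)w_n$. Summing the previous display over $j$ gives
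\begin{align*}
D^2\leq C\big(K+\log(1+|z|/w_n)+\log(1+D)\big).
\end{align*}
The last term can be absorbed into the left-hand side. Hence, with probability at least $1/2$, $X_{t_1}$ lies in the ball $\{|x|\leq2|z|+C\sqrt Kw_n\}$. It follows that $Z(t_0,z;N,y)$ is at most twice the contribution of this ball. For $x$ in the ball, \eqref{eq:concat} gives
\begin{align*}
T(t_1,x;N,y)\leq T(t_0,z';N,y)-T(t_0,z';t_1,x)+V_{t_1}(x).
\end{align*}
We insert this and use the bound on $M(t_0,t_1)$. The difference in the statement is then at most
\begin{align*}
CK\sigma_n+C\sigma_n\log\Big(1+\frac{|z|+|z'|}{w_n}\Big)+\frac{3|z'|^2+12|z|^2}{2(t_1-t_0)}.
\end{align*}
The claim follows because $t_1-t_0\geq126n$ and $w_n^2=n\sigma_n$.
\end{proof}

\subsection{Forcing two polymers to meet}

Throughout this section $n=2^j$. For a constant $K$, define
\begin{align*}
\cG_j\coloneqq\big\{M(2^i,2^l)\leq K+|l-j|\text{ for all }0\leq i<l\leq i+7\text{ with }l\leq j\text{ or }i\geq j+1\big\}.
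\end{align*}
This event is independent of $(\omega_t)_{n<t<2n}$. By Lemma~\ref{lem:M}, we can fix $K$ such that $\P(\cG_j)\geq1/2$ for all $j$. We can also fix $C_3$ such that
\begin{align}\label{eq:global}
\mathcal A_k\coloneqq\{M(s,t)\leq C_3\log t\text{ for all }0\leq s<t\text{ with }t\geq2^k\}\qquad\text{satisfies}\qquad\P(\mathcal A_k^c)\leq C2^{-k}.
\end{align}
Fix $r>0$. We say that a polymer measure $\mu_{0,x_0}^{N,y}$ is \emph{$n$-regular} if $|x_0|\leq r$, $N\geq n^4$ and $|y|\leq\upsilon_nN$. Below, ``large'' may depend on $r$, but the constants do not.

\begin{lemma}\label{lem:density}
There exist $c_0,K'>0$ such that the following holds on $\cG_j\cap\mathcal A_j$ for large $j$. Under every $n$-regular polymer measure, the density of $(X_n,X_{2n})$ at $(x,z)$ is at most
\begin{align*}
\exp\Big(K'\sigma_n+F(n,x;2n,z)-F(n,0;2n,0)-c_0\frac{|x|^2+|z|^2}n\Big).
\end{align*}
\end{lemma}

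\begin{proof}
We first treat the time interval $[0,n]$. Applying \eqref{eq:concat} at the points $(2^i,0)$ gives $T(0,x_0;n,0)-V_n(0)\geq-C\sigma_n$. For an upper bound, let $y_i$ be the position at time $2^i$, and put $\Delta_i\coloneqq y_{i+1}-y_i$. Using $\log(1+a)\leq a$, the energy $T$ of the $i$-th step, together with the potential at its ends, is at most
\begin{align*}
\sigma_{2^i}(K+j-i)+C_2\upsilon_{2^i}(|y_i|+|y_{i+1}|)-|\Delta_i|^2/2^{i+1}.
\end{align*}
Since $\upsilon_{2^i}$ decays geometrically, the middle terms add up to at most $C(r+|y_0-x_0|+\sum_i\upsilon_{2^i}|\Delta_i|)$. Moreover, $C\upsilon_{2^i}|\Delta_i|\leq C'\sigma_{2^i}+|\Delta_i|^2/2^{i+4}$, and the step from $x_0$ to $y_0$ is handled in the same way. We use a further $|\Delta_i|^2/2^{i+4}$ to integrate over the intermediate positions, at a total cost $e^{C\sigma_n}$. By the Cauchy--Schwarz inequality, the remaining quadratic terms add up to at least $3|x-x_0|^2/(8n)$. Thus, for large $n$,
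\begin{align*}
T(0,x_0;n,x)+\beta\omega_n(x)\leq C\sigma_n-\frac{|x|^2}{3n}.
\end{align*}

Next, Lemma~\ref{lem:outer} applies with $t_0=2n$ and with a constant in place of $K$. The two intervals ending at $N$ are controlled by $\mathcal A_j$ and $N\geq n^4$, and all others by $\cG_j$. Hence
\begin{align*}
T(2n,z;N,y)-T(2n,0;N,y)\leq C\sigma_n+\frac{|z|^2}{8n}.
\end{align*}
On $\cG_j$ we also have $V_{2n}(z)\leq C\sigma_n(1+\log(1+|z|/w_n))$. We insert these bounds into the formula for the density, and bound the normalization from below by \eqref{eq:concat} at $(n,0)$ and $(2n,0)$. The claim follows because the quadratic form $\frac13|x|^2+\frac12|z-x|^2-\frac18|z|^2$ is positive definite.
\end{proof}

For paths $\pi,\pi'$ on $[n,2n]$, define the energy and the \emph{overlap} by
\begin{align*}
H(\pi)\coloneqq\sum_{n<t<2n}\omega_t(\pi_t),\qquad O(\pi,\pi')\coloneqq\sum_{n<t<2n}R(\pi_t-\pi'_t).
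\end{align*}
Let $\nu$ be the deterministic finite measure on such paths given by
\begin{align*}
\nu(\dd\pi)\coloneqq\exp\Big(\frac{|\pi_{2n}-\pi_n|^2}{2n}-c_0\frac{|\pi_n|^2+|\pi_{2n}|^2}n-n\varphi\Big)\prod_{n<t\leq2n}q(\pi_t-\pi_{t-1})\,\dd\pi_n\cdots\dd\pi_{2n}.
\end{align*}
Write $F'\coloneqq F(n,0;2n,0)$, and set
\begin{align*}
\mathcal Y\coloneqq\iint e^{\beta H(\pi)+\beta H(\pi')-\beta^2O(\pi,\pi')}\nu(\dd\pi)\nu(\dd\pi'),\qquad\cB_j\coloneqq\big\{\mathcal Y\leq e^{2F'-(2K'+1)\sigma_n}\big\}.
\end{align*}
The event $\cB_j$ depends only on $(\omega_t)_{n<t<2n}$. By Lemma~\ref{lem:density}, on $\cG_j\cap\cB_j\cap\mathcal A_j$ any two $n$-regular polymer measures $\mu,\mu'$ satisfy
\begin{align}\label{eq:overlap}
\mu\otimes\mu'\big[e^{-\beta^2O(X,X')}\big]\leq e^{-\sigma_n}.
\end{align}

\begin{proposition}\label{prop:bottleneck}
There exists $c_1>0$ such that $\P(\cB_j)\geq c_1$ for all large $j$.
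\end{proposition}

\begin{proof}
Let $L$ be a large power of two. Put $k\coloneqq n/L$ and $p\coloneqq p_k$, so that $n\Lambda(p)=L$ and $p\sigma_n\leq\sqrt L$. For large $j$ we have $4p\leq1$. Let
\begin{align*}
\mathcal Z\coloneqq\int e^{\beta H}\dd\nu=\iint e^{F(n,x;2n,z)-c_0(|x|^2+|z|^2)/n}\dd x\,\dd z.
\end{align*}
We decompose the integral into cubes of side $Cw_k$. Since $G_k\leq C/p$, \eqref{eq:cubesum} and \eqref{eq:box} give $\E[\mathcal Z^p]\leq e^{L+C\log L}$.

Let $H'$ be an independent copy of $H$. Because $R\geq0$, the field $H(\pi)+H(\pi')$ has a larger covariance than the field $H(\pi)+H'(\pi')$, and their variances differ by $2O(\pi,\pi')$. Inequality (C), which here plays the role of the van den Berg--Kesten inequality, gives
\begin{align*}
\E[\mathcal Y^p]\leq\E[\mathcal Z^p]^2\leq e^{2L+C\log L}.
\end{align*}
On the other hand, \eqref{eq:lower_mom} and $\Lambda(2p)\geq4\Lambda(p)$ give $\E[e^{2pF'}]\geq e^{4L-C\log L}$. If $L$ is a sufficiently large constant, it follows that $\E[e^{2pF'}]\geq1$ and
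\begin{align*}
\E\big[e^{2pF'}\ind_{\cB_j^c}\big]\leq e^{(2K'+1)\sqrt L}\,\E[\mathcal Y^p]\leq\tfrac12\E[e^{2pF'}].
\end{align*}
Theorem~\ref{thm:scale} implies $\Lambda(4p)\leq C\Lambda(p)$ for small $p$, so $\E[e^{4pF'}]\leq e^{CL}$. The Cauchy--Schwarz inequality now yields $\P(\cB_j)\geq\frac14e^{-CL}$.
\end{proof}

\begin{lemma}\label{lem:scales}
With probability at least $1-Ce^{-ck}$, the event $\cG_j\cap\cB_j$ occurs for some $j\in[k,2k]$.
\end{lemma}

\begin{proof}
Let $h\geq8$ be a constant, and define $\cG_j^h$ like $\cG_j$, keeping only the conditions with $|l-j|\leq h$. For large $j\in3h\Z$, the events $\cG_j^h\cap\cB_j$ are independent and have probability at least $c_1/2$. Except on an event whose probability is exponentially small in $k$, they occur for at least $c_1k/(12h)$ values $j\in[k,2k]$.

Let $M_l\coloneqq\max_{l-7\leq i<l}M(2^i,2^l)$, where $i\geq0$. If $\cG_j^h\setminus\cG_j$ occurs, then $M_l>|l-j|>h$ for some $l$. The probability that this happens with $j\leq2k$ and $l>3k$ is at most $Ce^{-ck}$. The number of $j$ for which it happens with $l\leq3k$ is at most $\Sigma\coloneqq3\sum_{l\leq3k}M_l\ind_{M_l>h}$. The $M_l$ are independent along each residue class modulo $8$. By Lemma~\ref{lem:M} and H\"older's inequality, $\E[e^{c\Sigma}]\leq\exp(Cke^{-ch})$ with $c,C$ independent of $h$. If $h$ is large enough, $\P(\Sigma\geq c_1k/(12h))$ is therefore exponentially small in $k$.
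\end{proof}

We now turn a large overlap into loss of memory, by exchanging paths as in \cite{KM59}. Let $\eps_n\coloneqq\exp(-n^{\chi^2/3})$.

\begin{proposition}\label{prop:switch}
The following holds on $\cG_j\cap\cB_j\cap\mathcal A_j$ for large $j$. If $\mu_{0,x}^{N,y}$ and $\mu_{0,x'}^{N',y'}$ are $n$-regular, then for every Borel set $E\subset\R^d$,
\begin{align}\label{eq:switch}
\mu_{0,x}^{N,y}(X_{2n}\in E)-\eps_n\leq\frac{Z(0,x';N,y)\,Z(0,x;N',y')}{Z(0,x;N,y)\,Z(0,x';N',y')}\;\mu_{0,x'}^{N,y}(X_{2n}\in E).
\end{align}
\end{proposition}

\begin{proof}
\textbf{Step 1: most steps are short.} Let $\mu$ be $n$-regular. By Lemma~\ref{lem:density} and $M(n,2n)\leq C\log n$, we have $\mu(|X_n|+|X_{2n}|>n)\leq e^{-cn}$. Let $\lambda\coloneqq C\sqrt{\log n}$. A dyadic subinterval $[s,s+k]$ of $[n,2n]$, with $k\geq2$, is called \emph{bad} if
\begin{align*}
|X_s|,|X_{s+k}|\leq n^2\qquad\text{and}\qquad\big|X_{s+k/2}-\tfrac12(X_s+X_{s+k})\big|>\lambda w_k.
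\end{align*}
Given the positions at the multiples of $k$, the intervals of length $k$ are bad independently. By Lemma~\ref{lem:mid}, each is bad with probability at most $n^{-2\sigma_k}$. The probability that at least $l$ of them are bad is thus at most $e^{-\sigma_kl}$. We take $l=\lceil n^{\chi/2}/k\rceil$ and use $\sigma_k\geq ck^\chi$. Outside an event of probability $C(\log n)\exp(-cn^{\chi^2/2})$, the bad intervals of all lengths together cover at most $n^{\chi/2}\log_2n$ steps.

Suppose that $|X_n|+|X_{2n}|\leq n$ and that $[t,t+1]$ is not covered. Following the dyadic intervals that contain it, from large to small, the average velocity changes by at most $2\lambda\upsilon_k$ at length $k$. Inductively, their endpoints stay in the ball of radius $n^2$. Since $\upsilon_k$ is summable over dyadic $k$, we get $|X_{t+1}-X_t|\leq C\sqrt{\log n}$.

\smallskip\textbf{Step 2: exchanging the paths.} Let $X,X'$ be independent samples of the two polymer measures, and put $\Delta_t\coloneqq X_t-X'_t$. Given the paths, mark each $t\in(n,2n)$ independently with probability
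\begin{align*}
a_t\coloneqq\min\big(1,e^{-\Delta_t\cdot\Delta_{t+1}}\big).
\end{align*}
By \eqref{eq:overlap}, outside an event of probability $e^{-\sigma_n/2}$, there are at least $\sigma_n/(2\beta^2)\geq cn^\chi$ times with $|\Delta_t|\leq r_0$. On the event from Step 1, at least half of them also satisfy $|\Delta_{t+1}|\leq C\sqrt{\log n}$, and hence $a_t\geq e^{-C\sqrt{\log n}}$. For large $n$, the probability that no time is marked is therefore at most $\eps_n$.

Let $\Gamma_{x,x'}$ be the law of the marked pair multiplied by $Z(0,x;N,y)Z(0,x';N',y')$. Consider the map that exchanges $X_i$ and $X_i'$ for all $i\leq t$. It exchanges the starting points, and it preserves Lebesgue measure, the total potential energy and $X_{2n}$. It multiplies the Gaussian weight by $e^{-\Delta_t\cdot\Delta_{t+1}}$. It changes the sign of $\Delta_t\cdot\Delta_{t+1}$ and leaves $\Delta_s\cdot\Delta_{s+1}$ unchanged for $s\neq t$. Since $\min(1,e^{-a})=e^{-a}\min(1,e^a)$, we obtain
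\begin{align*}
\Gamma_{x,x'}(\text{the first mark is at }t,\ X_{2n}\in E)=\Gamma_{x',x}(\text{the first mark is at }t,\ X_{2n}\in E).
\end{align*}
Summing over $t$ gives \eqref{eq:switch}.
\end{proof}

\subsection{Proofs of the main results}

Replacing $\omega_t$ by $\omega_t(\cdot+tv)$ turns $\log Z(0,x;N,y)$ into $\log Z(0,x;N,y+Nv)+v\cdot(y-x)+N|v|^2/2$. It is therefore enough to consider $v=0$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
For $N\geq1$, let $k(N)\coloneqq\lfloor\frac18\log_2N\rfloor$. Let $N_0$ be the least integer, larger than a suitable constant depending on $r$, such that the following holds for all $N\geq N_0$: the event $\mathcal A_{k(N)}$ occurs, and $\cG_j\cap\cB_j$ occurs for some $j\in[k(N),2k(N)]$. By \eqref{eq:global} and Lemma~\ref{lem:scales}, $\P(N_0>N)\leq C(r)N^{-c}$.

Let $N\geq N_0$ and choose such a $j$. Then $n=2^j$ lies in $[\frac12N^{1/8},N^{1/4}]$, so $\upsilon_n\geq n^{-1/2}\geq N^{-1/8}$. Thus $\mu_{0,x}^{N',y'}$ is $n$-regular whenever $|x|\leq r$, $N'\geq N$ and $|y'|\leq N^{-1/8}N'$. Let $(N',y')$ and $(N'',y'')$ be two such endpoints. We apply \eqref{eq:switch} with $E=\R^d$, once for each order of the starting points $x$ and $0$, and get
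\begin{align*}
\sup_{|x|\leq r}\Big|\log\frac{Z(0,x;N',y')}{Z(0,0;N',y')}-\log\frac{Z(0,x;N'',y'')}{Z(0,0;N'',y'')}\Big|\leq2\eps_n\leq e^{-N^\gamma}
\end{align*}
for a small $\gamma>0$. The ratios therefore converge locally uniformly as $N''\to\infty$ and $y''/N''\to0$. We call the limit $B_0$, and (i) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1F1S}(i) and Theorem~\ref{thm:main}(ii)]
Almost surely, $\mathcal A_k$ holds for some $k$. For all large $n$, Lemma~\ref{lem:outer} then applies with $t_0=0$ and $K=C\log n$. For $N\geq2^8n$, $|y|\leq\upsilon_nN$ and all $z$, it gives
\begin{align}\label{eq:dominate}
\Big|\log\frac{Z(0,z;N,y)}{Z(0,0;N,y)}\Big|\leq C\sqrt n\log n+\frac{|z|^2}{8n}.
\end{align}
The same bound holds for $B_0(z)$. Choosing $n$ of order $|z|^{4/3}$ shows that $B_0$ has slope $0$. By stationarity, \eqref{eq:dominate} is also available at every starting time. It justifies dominated convergence in
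\begin{align}\label{eq:recursion}
\frac{Z(s,x;N,y)}{Z(s+1,0;N,y)}=\int q(z-x)e^{\beta\omega_{s+1}(z)}\frac{Z(s+1,z;N,y)}{Z(s+1,0;N,y)}\dd z\longrightarrow e^{\cS_{s,s+1}B_{0,s+1}(x)}.
\end{align}
Hence $(B_{0,s})$ is a global solution.

By \eqref{eq:recursion}, the transition density of the polymer from $(s,x)$ to $(s+1,z)$ converges pointwise to
\begin{align*}
q(z-x)\exp\big(\beta\omega_{s+1}(z)+B_{0,s+1}(z)-\cS_{s,s+1}B_{0,s+1}(x)\big).
\end{align*}
This is a probability density, so Scheff\'e's lemma gives convergence in total variation on finite time intervals. Finally, let $N$ and $n$ be as in the previous proof. We use \eqref{eq:switch} with two equal endpoints, so that the fraction is $1$, and send the endpoint to infinity. The laws of $X_{2n}$ under $\mu_x^0$ and $\mu_0^0$ are then within $\eps_n$ in total variation. The two chains have the same transition kernels, so this remains true at time $N\geq2n$.
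\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1F1S}(ii) and (iii)]
By \eqref{eq:global} and \eqref{eq:upper_reg}, almost surely, for large $N$, all $|x|\leq r$ and all $y$,
\begin{align*}
T(0,x;N,y)+\beta\omega_N(y)=-\frac{|y-x|^2}{2N}+O\big(\sqrt N\log(N+|y|)\big).
\end{align*}
If $\sup_y|g_N(y)|/(N+|y|)\to0$, then for every $\delta>0$ the region $|y|>\delta N$ contributes a vanishing fraction of $e^{\cS_{0,N}g_N(x)}$. On the remaining region, Theorem~\ref{thm:main}(i) shows that $Z(0,x;N,y)/Z(0,0;N,y)$ is uniformly close to $e^{B_0(x)}$ when $\delta$ is small and $N$ is large. This proves the convergence, and the same argument applies along any subsequence. For $g_N=0$, the region $|y|>N^{7/8}$ contributes a fraction at most $e^{-cN^{3/4}}$, which gives the rate.

For (iii), let $g_N\coloneqq h_N-h_N(0)$. These functions have a common law and slope $0$. Hence $\sup_y|g_N(y)|/(N+|y|)\to0$ in probability, and almost surely along a subsequence. Since $h_0-h_0(0)=\cS_{0,N}g_N-\cS_{0,N}g_N(0)$, part (ii) gives $h_0-h_0(0)=B_0$. The same argument applies at every time $s$.

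The law of $B_0$ is invariant, by part (i) and because $B_{0,1}$ is independent of $\omega_1$. Conversely, let $g$ be sampled from an invariant distribution with slope $0$, independently of $\omega$. Modulo constants, $\cS_{0,N}g$ has the law of $g$ for every $N$, and by (ii) it converges almost surely to $B_0$. The two laws therefore coincide.
\end{proof}

\end{document}
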